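\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Whit}{\mathrm{Whit}}
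\newcommand{\coeff}{\mathrm{coeff}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\mult}{\mathrm{em}}
\newcommand{\ms}{\mathsf{m}}
\newcommand{\hk}{\mathbf{h}}
\newcommand{\rv}{\rho^\vee}
\newcommand{\av}{\alpha^\vee}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\title[Microstalks and Whittaker coefficients]{Every generically regular microstalk is a sum of Whittaker coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nadler and Taylor identified the microstalk of nilpotent sheaves on $\Bun_G(X)$ along the Kostant component of the global nilpotent cone with the Whittaker functional. For constructible sheaves, we identify the microstalk along every generically regular component. It is the Whittaker functional precomposed with the Hecke functor of a representation $M_\lambda$ of the dual group, and $\dim M_\lambda$ is the multiplicity of the component in the Hitchin fiber. The representation is a tensor product of fundamental factors, which are reducible unless they are minuscule, and we determine these factors in all types. In particular, every Whittaker coefficient is a direct summand of a microstalk. The proof degenerates split Hitchin fibers and studies arcs on the subregular singularity.
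\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $G$ is a connected complex reductive group, $G^\vee$ is its dual group, and $X$ is a connected smooth projective complex curve of any genus $g$. Sheaves have complex coefficients.

\subsection{Main result}
Write $\Lambda\subset T^*\Bun_G(X)$ for the global nilpotent cone, and $\Sh^c_\Lambda(\Bun_G(X))$ for the dg category of constructible complexes with singular support in $\Lambda$. Each irreducible component of $\Lambda$ has a microstalk functor. It is exact for the perverse $t$-structure, and its Euler characteristic is the multiplicity of the component in the characteristic cycle.

Nadler and Taylor~\cite{NT} proved that the microstalk along the component $\Lambda_0$ meeting the Kostant section is the shifted Whittaker functional, which we denote by $\Whit$. Geometric Langlands therefore turns this microstalk into global sections on $\Loc_{G^\vee}(X)$. We ask what happens to the other microstalks.

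Fix $x\in X$, and let $H_V$ be the Hecke functor at $x$ attached to a representation $V$ of $G^\vee$. The functors $\Whit\circ H_V$ only see Higgs fields that are regular at the generic point of $X$, so we consider the generically regular components of $\Lambda$. Up to translation by bundles for the center of $G$, there is one such component $\Lambda_\lambda$ for each dominant coweight $\lambda$. Its general point is a Higgs field preserving a Borel reduction, whose $i$th simple root component has $n_i=\langle\alpha_i,\lambda\rangle$ zeros. Let $\ms_\lambda$ be the microstalk along $\Lambda_\lambda$.

Our main result, Theorem~\ref{main}, gives representations $M_\lambda$ of $G^\vee$, independent of $X$, such that
\beq\label{eq:main}
\ms_\lambda\simeq\Whit\circ H_{M_\lambda}\quad\text{on }\Sh^c_\Lambda(\Bun_G(X)).
\eeq
Moreover, the scheme-theoretic multiplicity of $\Lambda$ along $\Lambda_\lambda$ is $\dim M_\lambda$. For adjoint $G$ we have
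\beq\label{eq:prod}
M_\lambda=\bigotimes\nolimits_i M_i^{\otimes n_i},
\eeq
and the general case is obtained by adjusting the central character.

The factor $M_i$ contains the $i$th fundamental representation once, and equals it only in the minuscule case. Theorem~\ref{characters} determines all of the $M_i$. For classical $G^\vee$ with standard representation $V$, and a node $b$ other than a spin node, the answer is
\beq\label{eq:classical}
M_b=\begin{cases}
\wedge^bV & G^\vee=SL_n,\ Sp_{2n},\\
\bigoplus_{j\ge0}(\wedge^{b-j}V)^{\oplus(\lfloor j/2\rfloor+1)} & G^\vee=Spin_{2n+1},\\
\bigoplus_{j\ge0}(\wedge^{b-2j}V)^{\oplus(j+1)} & G^\vee=Spin_{2n}.
\end{cases}
\eeq
In the exceptional types the characters are the unique solutions of explicit triangular equations. Their dimensions come from a ratio of factorials (Proposition~\ref{dimension}) and are listed below. The arms and the central node are those of the subregular singularity, and each arm is read from its outer end.
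\beq\label{eq:table}
\text{\small
\begin{tabular}{l|l|l}
 & arms & central node\\\hline
$G_2$ & $(8)$ & $30$\\
$F_4$ & $(27,405)$, $(80)$ & $4620$\\
$E_6$ & $(27,405)$, $(27,405)$, $(80)$ & $4620$\\
$E_7$ & $(56,1808,45632)$, $(135,12393)$, $(1024)$ & $1021020$\\
$E_8$ & $(250,39375,5206250,642796875)$, & $77636318760$\\
 & $(4374,17773749)$, $(229376)$ &
\end{tabular}}
\eeq
The last entry is Chebyshev's ratio $30!/(15!\,10!\,6!)$.

F\ae rgeman and Raskin~\cite{FR} proved that the functors $\Whit\circ H_V$ are exact, and we use their theorem as well as that of \cite{NT}. The closest earlier result is due to Bogdanova~\cite{Bo}. She showed, also for twisted sheaves, that the Whittaker coefficient of a divisor of degree $\lambda$ is a microstalk if the singular support omits the generically regular components below $\Lambda_\lambda$. In the untwisted case, \eqref{eq:main} removes this hypothesis and gives the contribution of every lower component. It follows that each Whittaker coefficient is a direct summand of a microstalk (Corollary~\ref{summand}).

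For $GL_n$, the multiplicities of the generically regular components were found by Hausel and Hitchin~\cite{HH} using very stable Higgs bundles. Gonz\'alez~\cite{Go} classified the very stable points of Borel type for general $G$, and they require minuscule data. We know of no earlier calculation of the multiplicities that involve a non-minuscule coweight; see \cite{BF} for recent work on the general problem.

\begin{remark}
The theorem of \cite{NT} holds over any field and without finiteness conditions on stalks. We prove \eqref{eq:main} for constructible sheaves over $\CC$, and do not know whether it extends to sheaves of infinite rank. We say nothing about the irregular components. In the exceptional types, our proof that $M_\lambda$ is an actual, rather than virtual, representation uses the geometric Langlands theorem~\cite{GLC}. The multiplicity formula does not use it.
\end{remark}

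\subsection{Overview}
Sect.~\ref{exact} reduces an isomorphism of exact functors to an equality of Euler characteristics. In Sect.~\ref{split} we define the character of $M_\lambda$ by degenerating Hitchin fibers with split characteristic polynomial, and in Sect.~\ref{factor} we prove \eqref{eq:prod}. In Sect.~\ref{laplace} a homogeneous arc in the nilpotent cone gives a differential equation for these characters. We apply this to arcs on the subregular singularity in Sect.~\ref{subreg}, and solve the equations in Sect.~\ref{calc}. In Sect.~\ref{hecke} and Sect.~\ref{cc} we calculate the action of Hecke functors on characteristic cycles. Sect.~\ref{micro} finishes the proof.

Several of the methods have antecedents. The local models follow Grinberg, Kazhdan and Drinfeld~\cite{Dr}. The differential equation is a relative of the quantum differential equations of \cite{BG,BMO}, and its wall terms are counted as in \cite{AB}. The discrepancy estimate is modeled on de Fernex and Docampo~\cite{dFD}. Hecke correspondences act on cycles as in global Springer theory~\cite{Y}; compare also \cite{BBMY}.

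\section{General results}

\subsection{Exact functors}\label{exact}

\begin{prop}\label{functors}
Let $F_1,F_2$ be $t$-exact dg functors from $\Sh^c_\Lambda(\Bun_G(X))$ to perfect complexes of vector spaces. Suppose there is a quasicompact open substack $U$ such that both vanish on sheaves that are zero on $U$. If $\chi F_1=\chi F_2$, then $F_1\simeq F_2$.
\end{prop}
\begin{proof}
Let $\mathcal A$ be the quotient of the heart by the objects that are zero on $U$. It has a faithful exact functor to perverse sheaves on $U$, so it has finite length objects and finite dimensional Hom spaces. The exact contravariant functor $F_i(-)^*$ on $\mathcal A$ is represented by an injective object $I_i$ of $\mathrm{Ind}\,\mathcal A$. This object is the injective hull of its socle, so it is determined by the dimensions of $F_i$ on simple objects. Hence $I_1\simeq I_2$, and $H^0F_1\simeq H^0F_2$ on the homotopy category.

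Write $F_1$ as a filtered colimit of functors $\Hom(P_j,-)$. Then $\Hom(F_1,F_2)=\lim F_2(P_j)$. Cohomology commutes with cofiltered limits of perfect complexes, so every transformation $H^0F_1\to H^0F_2$ lifts to $F_1\to F_2$. A lift of an isomorphism is an isomorphism.
\end{proof}

\subsection{Split Hitchin fibers}\label{split}
For the rest of this section $G$ is adjoint of rank $r$. Fix $T\subset B$, with Weyl group $W$, fundamental coweights $\varpi_i$, and $\rv=\sum\varpi_i$. Put $\frc=\frt/W$. We write $z^\mu$ for the monomial of a coweight $\mu$, and identify $W$-invariant Laurent polynomials with virtual representations of $G^\vee$. ``Lower terms'' refers to the dominance order.

Let $L$ be a line bundle on $X$, and $\sigma$ a nonzero section having at least one zero. Let $\cM\to\frt$ be the stack of triples $(E,\varphi,a)$, where $E$ is a $G$-bundle, $a\in\frt$, and $\varphi\in H^0(\frg_E\otimes L)$ has the characteristic polynomial of $a\sigma$ and is regular at the zeros of $\sigma$. If $a$ is regular, then $\varphi$ is regular everywhere.

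The Grothendieck--Springer map $\tilde\frg\to\frg\times_\frc\frt$ is an isomorphism over regular elements. So each point of $\cM$ has a unique $B$-reduction that contains $\varphi$ and maps it to $a\sigma$. If $E_T$ is the associated $T$-bundle, we call
\[
\mu=\deg E_T+(\deg L)\rv
\]
the \emph{type} of the point. When $a=0$, the simple root component $\varphi_i\in H^0(\alpha_i(E_T)\otimes L)$ has $\langle\alpha_i,\mu\rangle$ zeros, and $\varphi$ is regular exactly away from the zeros of the $\varphi_i$. The \emph{Kostant Higgs bundle} $(\rv(L^{-1}),\sum e_{\alpha_i})$ has type $0$. Its automorphism group scheme is the vector group $\bigoplus_jL^{-m_j}$, where the $m_j$ are the exponents of $G$.

Consider a trait $\Spec\CC[[v]]\to\cM$ with generic type $\mu$ and special type $\lambda$. The generic reduction extends to the complement of finitely many points $y$ of the special fiber, at which $\varphi$ is not regular. Resolve it by blowing up. The exceptional curves over $y$ map to the flag variety. Their total class, counted with multiplicity in the special fiber, is a sum $\beta_y$ of positive coroots, which we call the \emph{defect}. It depends only on the formal neighborhood of $y$, and vanishes exactly when the reduction extends over $y$. Comparing degrees gives
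\beq\label{eq:defect}
\lambda-\mu=\sum\nolimits_y\beta_y.
\eeq

Let $\cM^\mu$ be the stack of points of type $\mu$ together with their reduction, and let $Z^\mu$ be the closure of its image in $\cM$.

\begin{prop}\label{geometry}
\begin{enumerate}
\item $\cM^\mu$ is locally closed in $\cM$, and is smooth over $\frt$ of relative dimension $\dim\frn\cdot\deg L+r(g-1)$.
\item $\cM\to\frt$ is a flat local complete intersection of the same relative dimension, and $[\cM]=\sum_\mu[Z^\mu]$.
\item The irreducible components of the zero fiber $\cM_0$ are the closures $\Lambda_\lambda$ of the stacks $\cM^\lambda_0$, for $\lambda$ dominant.
\item The action of $w\in W$ on $a$ takes $Z^\mu$ to $Z^{w\mu}$.
\end{enumerate}
\end{prop}
\begin{proof}
The relative tangent complex of $\cM^\mu$ is $R\Gamma$ of $\frb_E\to\frn_E\otimes L$. The cokernel of this map is torsion, since $\varphi$ is generically regular. This gives smoothness and the dimension. The map to $\cM$ is a monomorphism of finite type. By \eqref{eq:defect} it is proper over the open substack of types $\le\mu$. This proves (1).

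The relative tangent complex of $\cM$ is $R\Gamma$ of $\frg_E\to\frg_E\otimes L\to\bigoplus_jL^{m_j+1}$, in degrees $-1,0,1$. The last cokernel is again torsion, so there is no cohomology in degree $2$. Riemann--Roch gives the dimension in (1) as the expected dimension, and by (1) every fiber has this dimension. Over $\frt^\reg$ the strata are open. This proves (2).

Conjugating by $\rv$ and rescaling $\varphi$ contracts $\cM_0^\lambda$ onto the connected space of divisors of the $\varphi_i$. So $\cM_0^\lambda$ is smooth and connected, and it is nonempty exactly for dominant $\lambda$. This proves (3); compare \cite[2.5]{FR}.

For (4), take $a$ regular and $\alpha$ simple. The reductions for $a$ and $s_\alpha a$ lie in one reduction to the minimal parabolic of $\alpha$, so their types $\mu,\mu'$ differ by a multiple of $\av$. They are the two eigenlines of a regular rank two Higgs field with eigenvalues $\pm\alpha(a)\sigma/2$. These lines meet exactly along the divisor of $\sigma$, which gives $\langle\alpha,\mu+\mu'\rangle=0$.
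\end{proof}

Let $0^!$ be the Gysin map \cite{Fu} of $0\in\frt$. Define integers $m_{\lambda\mu}\geq0$ and Laurent polynomials $M_\lambda$ by
\beq\label{eq:def}
0^![Z^\mu]=\sum\nolimits_\lambda m_{\lambda\mu}[\Lambda_\lambda],\qquad M_\lambda=\sum\nolimits_\mu m_{\lambda\mu}z^\mu.
\eeq
By Proposition~\ref{geometry} and \eqref{eq:defect}, $M_\lambda$ is $W$-invariant and equals $z^\lambda$ plus lower terms. So the $M_\lambda$ are a basis of the representation ring, $M_0=1$, and $M_\lambda$ is the irreducible character when $\lambda$ is minuscule. Also $\dim M_\lambda=M_\lambda(1)$ is the multiplicity of $\cM_0$ along $\Lambda_\lambda$. We abbreviate $M_{\varpi_i}$ to $M_i$.

\subsection{Factorization}\label{factor}
Let $\xi$ be a point of $\cM$, and let $y_1,\dots,y_n$ be the points where its Higgs field is not regular. Using $\sigma$ to trivialize $L$ near $y_j$, we obtain arcs $\psi_j\in\frg[[t]]$ with constant characteristic polynomial. Consider deformations of the pair $(\psi_j,a)$ that preserve this condition, up to $G[[t]]$-conjugacy. The middle cohomology of $\frg[[t]]\to\frg[[t]]\to\frc[[t]]$ is torsion, so the tangent space is finite dimensional. Hence there is a versal ring $R_j$ over $\widehat\cO_{\frt,a}$.

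\begin{prop}\label{local}
Restriction from deformations of $\xi$ to the fiber product over $\frt$ of the deformations of the $\psi_j$ is smooth.
\end{prop}
\begin{proof}
We may assume $n\ge1$, by adding a point. Take a deformation of $\xi$ over an Artin ring, and extensions of $a$ and of the $\psi_j$ over a small thickening. Regular Higgs fields with given characteristic polynomial form a gerbe under a smooth commutative group. So the deformation extends over the affine curve $X\setminus\{y_j\}$, and any two extensions over a punctured disc are isomorphic. Now glue by the Beauville--Laszlo theorem.
\end{proof}

Thus the complete local ring of a smooth chart at $\xi$ and the completed tensor product of the $R_j$ over $\widehat\cO_{\frt,a}$ become isomorphic, together with their families of arcs, after adjoining variables.

\begin{prop}\label{product}
The polynomial $M_i$ is independent of $(X,L,\sigma)$, and $M_\lambda=\prod_iM_i^{\langle\alpha_i,\lambda\rangle}$.
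\end{prop}
\begin{proof}
Choose $\xi\in\cM_0^\lambda$, on no other component of $\cM_0$, such that the zeros $y_j$ of the $\varphi_i$ are simple and disjoint. Let $\varphi_{i(j)}$ be the one that vanishes at $y_j$. The reduced stack of $\cM_0$ is smooth at $\xi$, so each $R_j/(a)$ has regular reduction. Lift its regular parameters to a tuple $u_j$ in $R_j$. Then $R_j$ is finite over $\widehat\cO_{\frt,0}[[u_j]]$.

The number $m_{\lambda\mu}$ is the generic degree over $\widehat\cO_{\frt,0}[[u_1,\dots,u_n]]$ of the type $\mu$ components of $\Spec\widehat\bigotimes R_j$. So it counts the lifts of type $\mu$ of a general formal curve in this base, allowing roots of the parameter. A lift is a tuple of lifts to the $\Spec R_j$. By \eqref{eq:defect},
\[
M_\lambda=\prod\nolimits_jM(\psi_j),\qquad M(\psi_j)=\sum z^{\varpi_{i(j)}-\beta},
\]
where the sum is over the lifts to $\Spec R_j$, and $\beta$ is the defect of the lift.

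Over $\CC((t))$ the arc $\psi_j$ is conjugate to $\sum e_{\alpha_i}$, whose centralizer is a vector group. So we may glue $\psi_j$ into the Kostant Higgs bundle of any other triple $(X',L',\sigma')$. By Proposition~\ref{local} the resulting point lies on only one component, and its type is $\varpi_{i(j)}$. The same count now shows that $M(\psi_j)$ is the polynomial $M_{i(j)}$ of that triple.
\end{proof}

The construction is compatible with products of groups, so from now on in this section $G$ is simple.

\subsection{A differential equation}\label{laplace}
Fix an invariant inner product on coweights. Put $\Delta z^\mu=(\mu,\mu)z^\mu$ and $\partial_\nu z^\mu=(\nu,\mu)z^\mu$, and consider
\beq
\cD_s=\Delta-s\sum_{\alpha>0}\frac{1+z^{-\av}}{1-z^{-\av}}\,\partial_{\av}.
\eeq
This is the Heckman--Opdam Laplacian with coupling $-s$. It is triangular on the basis of $W$-orbit sums, with diagonal entries
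\[
E_s(\mu)=(\mu,\mu-2s\rv).
\]

Let $\gamma\in\frg[t]$ be nilpotent, and regular for $t\neq0$. Call it \emph{homogeneous of slope} $s>0$ if, for some rational cocharacter $\eta$,
\[
u\,\mathrm{Ad}_{\eta(u)}\gamma(t)=\gamma(u^{\tau}t),\qquad \tau=1/s.
\]
Its type $\lambda$ records the orders of vanishing of its simple root components. Call $\nu$ \emph{adjacent} to $\gamma$ if some nilpotent $\psi\in\frg[[v,t]]$ with $\psi(0,t)=\gamma$ has defect $\lambda-\nu$.

\begin{prop}\label{eigen}
Some nonzero linear combination $\Phi$ of the $M_\nu$, with $\nu$ adjacent to $\gamma$, satisfies $\cD_s\Phi=E_s(\lambda)\Phi$.
\end{prop}
\begin{proof}
\emph{Step 1: a fixed point.} Take $X=\PP^1$, $L=\cO(\infty)$ and $\sigma=1$. Let $\GG_m$ act with weight $\tau$ on the affine line and weight $1$ on $\sigma$; we pass to a finite cover of $\GG_m$ without rescaling weights. Then $a$ has weight $1$, and the fiber of $L$ at $\infty$ has weight $1-\tau$.

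On $\PP^1\setminus\{0,\infty\}$, the isomorphisms between $\gamma$ and the Kostant Higgs bundle form an equivariant torsor under a vector group. This torsor has an invariant section. Gluing along it gives an equivariant point $\xi\in\cM_0^\lambda$. Add a trivialization of $E$ to high order at $\infty$. We obtain a smooth chart $U$ of $\cM$, which is a quasiprojective $\GG_m$-scheme with a fixed point over $\xi$. We keep the notation $\xi,Z^\mu,\Lambda_\nu$ in this chart.

Choose an irreducible component $F$ of $U^{\GG_m}$ through $\xi$. By localization \cite{EG}, an equivariant cycle class $C$ comes from a unique localized class on $U^{\GG_m}$. Let $\mult(C)$ be the coefficient of $[F]$ in it, with the equivariant parameter set to $1$. An operational class of degree one multiplies $\mult$ by its weight at $\xi$. Put $\Phi=\sum_\mu\mult(Z^\mu)z^\mu$. Since the coordinates of $a$ have weight $1$, \eqref{eq:def} gives
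\beq\label{eq:Phi}
\Phi=\sum\nolimits_\nu\mult(\Lambda_\nu)M_\nu.
\eeq
Only components that contain $F$ contribute, and their types are adjacent to $\gamma$. If $\nu$ is the generic type of $F$, then $\Lambda_\nu$ is smooth at the generic point of $F$, so $\mult(\Lambda_\nu)$ is the inverse of a product of nonzero weights. Hence $\Phi\neq0$.

\emph{Step 2: a relation between divisors.} Let $Z$ be the normalization of a component of $Z^\mu$. Let $\pi:Y\to\PP^1\times Z$ be the closure of the $B$-reduction in $E/B$. It is an isomorphism away from the locus where $\varphi$ is not regular. This locus is finite over $Z$, avoids $\infty$, and lies over the walls $\alpha(a)=0$. In particular it has codimension at least two.

Let $\theta$ be the coweight-valued equivariant first Chern class of $E_T$ on $Y$. Its restriction $\theta_\infty$ to $\infty$ is defined on all of $U$. Since $Z$ is normal, a line bundle on the complement of the above locus is determined by its degree and its restriction to $\infty$. Therefore
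\[
\theta=\pi^*\bigl(\theta_\infty+(\mu-\rv)[0]\bigr)+\epsilon,
\]
where $\epsilon$ is a coweight-valued $\pi$-exceptional Cartier divisor. On the other hand, $(\theta,\theta)$ is the pullback of a characteristic class $\kappa$ of the $G$-bundle. Push forward to $Z$. The cross term vanishes by the projection formula, so
\[
\pr_*\kappa=2(\mu-\rv,\theta_\infty)+\tau(\mu-\rv,\mu-\rv)+\pr_*\pi_*(\epsilon,\epsilon).
\]
The $\varphi_i$ do not vanish at $\infty$, so $\theta_\infty$ has weight $(\tau-1)\rv$ at $\xi$. The first two terms on the right thus have total weight $\tau E_s(\mu)+c$, with $c$ independent of $\mu$. The same calculation on the single curve $\PP^1\times\{\xi\}$ shows that $\pr_*\kappa$ has weight $\tau E_s(\lambda)+c$. Hence
\beq\label{eq:relation}
\tau\bigl(E_s(\mu)-E_s(\lambda)\bigr)\mult(Z)=-\mult\bigl(\pr_*\pi_*(\epsilon,\epsilon)\bigr).
\eeq
The cycle on the right is a divisor supported over the walls, so we may calculate it at their generic points.

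\emph{Step 3: the walls.} Let $D$ be a component of $U$ over the wall of a positive root $\alpha$, and let $\nu$ be its generic type. At a general point of $D$ the centralizer of $a$ has semisimple rank one. At each of the $m$ points where $\varphi$ is not regular, it is conjugate to $a+t^ke_\alpha$. A multiple zero can be split by Proposition~\ref{local}, so $k=1$. The $\mathfrak{sl}_2$ part of the versal deformation is
\[
\begin{pmatrix}c&t-t_0\\0&-c\end{pmatrix},\qquad c=\pm\alpha(a)/2.
\]
On the branch $c=\alpha(a)/2$ the $B$-reduction is constant. On the other branch it is the line spanned by $(t-t_0,\alpha(a))$, which is resolved by one blowup, with defect $\av$.

So $U$ has $2^m$ smooth branches along $D$, each transverse to the wall. Of these, $\binom mj$ have type $\nu-j\av$, and on each of them $-\pr_*\pi_*(\epsilon,\epsilon)$ contains $D$ with coefficient $j(\av,\av)$. The reflection $s_\alpha$ exchanges the branches with $j=0$ and $j=m$. Thus $m=\langle\alpha,\nu\rangle$ by Proposition~\ref{geometry}(4).

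Put $q=z^{-\av}$. Taking the divisor of $\alpha(a)$ gives $\Phi=\sum_D\mult(D)z^\nu(1+q)^m$. The contribution of this wall to the generating function of the right side of \eqref{eq:relation} is
\[
(\av,\av)\sum\nolimits_D\mult(D)\,z^\nu\,mq(1+q)^{m-1}=\frac{2q}{1-q}\,\partial_{\av}\Phi.
\]
Sum over $\alpha>0$ and multiply by $s$. Since $2\rv=\sum\av$, the result is $\cD_s\Phi=E_s(\lambda)\Phi$.
\end{proof}

\subsection{Arcs on the subregular singularity}\label{subreg}
In type $A$ every $\varpi_i$ is minuscule, so assume that $G$ is of another type. We recall some facts from \cite{Sl}.

Let $S$ be the intersection of the nilpotent cone $\cN\subset\frg$ with a subregular Slodowy slice. The map $S\to\cN/G$ is smooth, and the Springer resolution pulls back to the minimal resolution $\tilde S\to S$. Normalize the contracting $\GG_m$-action so that the symplectic form has weight $1$. Then $S$ is a hypersurface in $\CC^3$, whose weights and degree $(w_1,w_2,w_3;d)$ are as follows.
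\[
\begin{array}{ll|ll}
B_n&(n,n,1;2n)&F_4,E_6&(6,4,3;12)\\
C_{n-1},D_n&(n-1,n-2,2;2n-2)&E_7&(9,6,4;18)\\
G_2&(3,2,2;6)&E_8&(15,10,6;30)
\end{array}
\]

The exceptional divisor consists of a central curve $C$, which is fixed pointwise with normal weight $1$, and two or three chains attached to it, the \emph{arms}. Each exceptional curve maps to a line in $G/B$ whose class is a simple coroot, and every simple coroot occurs. The component $\varphi_i$ vanishes to order one along the curves of class $\av_i$, and nowhere else on $\tilde S$.

Fix an arm. Number its curves $1,\dots,p-1$ from the outer end, give $C$ the number $p$, and number the corresponding nodes in the same way. Then $\av_j=2\varpi_j-\varpi_{j-1}-\varpi_{j+1}$ for $j<p$, where $\varpi_0=0$. The two tangent weights at a fixed point add up to $1$. So at the outer fixed point of the arm they are $1-p$ and $p$.

For $1\le b<p$, let $\gamma_b$ be the arc $t\mapsto t^b$ in the attracting line of this outer point. It has type $b\varpi_1$. Let $\gamma_p$ be the attracting line of a point of $C$ that lies on no arm. It has type $\varpi_p$. In both cases $\gamma_b$ is homogeneous of slope $s=b/p$.

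\begin{prop}\label{wedge}
If $b<p$ and $\nu$ is adjacent to $\gamma_b$, then $b\varpi_1-\nu$ lies in the span of $\av_1,\dots,\av_{p-1}$. Only $\varpi_p$ is adjacent to $\gamma_p$.
\end{prop}
\begin{proof}
Let $\psi(v,t)$ be a nilpotent deformation of $\gamma_b$. By smoothness we may conjugate it into $S$. Resolve the rational map $\Spec\CC[[v,t]]\dashrightarrow\tilde S$ by blowing up. The image of the exceptional locus is connected, and contains the starting point of the lift of $\gamma_b$. So it suffices to show that no exceptional curve $K$ maps onto $C$.

Suppose one does. Let $k$ be its multiplicity in the pullback of $C$, and let $A$ be its log discrepancy over $\Spec\CC[[v,t]]$. The pullback of the symplectic form vanishes along $K$ to order exactly $k-1$. It is also a regular multiple of $dv\wedge dt$, being regular away from the closed point. Hence $A\le k$.

Choose a homogeneous function $f$ on $S$, of weight $w>0$, that is nonzero on $\gamma_b$. It vanishes along $C$ to order at least $w$, and $f(\psi(0,t))$ has order $ws$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the divisor $\{v=0\}+(ws)^{-1}\operatorname{div}f(\psi)$ is log canonical. Therefore
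\[
A\ge\operatorname{ord}_K(v)+\frac{wk}{ws}>k,
\]
since $s\le1$. This is a contradiction.
\end{proof}

Write $[y^b]$ for the coefficient of $y^b$. For $1\le b\le p$, put
\beq\label{eq:F}
F_b=[y^b]\,(1+M_1y+\dots+M_py^p)^{b/p}.
\eeq
This is $(b/p)M_b$ plus a polynomial in $M_1,\dots,M_{b-1}$, and $F_p=M_p$.

\begin{prop}\label{arm}
The eigenfunction $\Phi$ constructed from $\gamma_b$ is a nonzero multiple of $F_b$. In particular, $F_b$ is an eigenfunction of $\cD_{b/p}$.
\end{prop}
\begin{proof}
For $b=p$ this is immediate from Proposition~\ref{wedge}. Let $b<p$. By that proposition and Proposition~\ref{product}, $\Phi$ is a combination of the monomials $\prod_{j<p}M_j^{n_j}$ with $\sum jn_j=b$.

Given a Laurent polynomial with top exponent $\lambda$, call its \emph{face} the sum of the terms $z^\mu$ with $\lambda-\mu$ in the span of $\av_1,\dots,\av_{p-1}$. Put $x_j=z^{\varpi_j-\varpi_{j-1}}$ for $j\le p$. By Weyl invariance, the face of $M_j$ is the $j$th elementary symmetric function of $x_1,\dots,x_p$. So our monomials have linearly independent faces, and $\Phi$ is determined by its face.

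Normalize the coroots of the arm to have square length $2$. On faces, $\cD_s$ acts by the corresponding operator for $GL_p$, up to a constant. For a partition $\mu\ne(b)$ of $b$, we have
\beq\label{eq:partition}
E_s(b\varpi_1)-E_s(\mu)=2\sum\nolimits_{i<j}\mu_j(\mu_i-s)>0.
\eeq
So the symmetric eigenfunction of degree $b$ with eigenvalue $E_s(b\varpi_1)$ is unique up to scale. It is the one-row Jack polynomial $[y^b]\prod_j(1+x_jy)^s$, by \cite[Proposition 2.1]{St}. This is the face of $F_b$.
\end{proof}

\begin{prop}\label{dimension}
Let $s=b/p$, and write $u!=\Gamma(u+1)$. Then
\beq\label{eq:dimension}
[y^b]\Bigl(1+\sum_{j=1}^p(\dim M_j)\,y^j\Bigr)^{s}=\frac{(ds)!\,s!}{(w_1s)!\,(w_2s)!\,(w_3s)!}.
\eeq
\end{prop}
\begin{proof}
We continue with the notation of Proposition~\ref{eigen}. Put $b'=b$ if $b<p$, and $b'=1$ if $b=p$. The coefficient of $M_\lambda$ in $F_b$ is $\binom s{b'}\ne0$. So $F$ lies in $\Lambda_\lambda$, and \eqref{eq:Phi} gives
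\[
F_b(1)=\binom{s}{b'}\,\frac{\mult([U_0])}{\mult(\Lambda_\lambda)},
\]
where $U_0$ is the scheme-theoretic zero fiber of $U\to\frt$.

Near $\xi$, the component $\Lambda_\lambda$ is a smooth space of sections of $\frn/B$, and $U_0$ is a local complete intersection space of sections of $\cN/G$. The cone of the map between their tangent complexes is supported at $t=0$, and may be calculated on $\tilde S\to S$. It is the complex of $\CC[t]$-modules
\[
\gamma_b^*T\tilde S\longrightarrow\gamma_b^*T\CC^3\longrightarrow\gamma_b^*N_{S/\CC^3},
\]
with finite dimensional cohomology $H^0$ and $H^1$.

A free module on a generator of weight $w$ has the weights $\tau(ws-j)$, for $j\ge0$. In units of $\tau$, the character of $H^0-H^1$ is therefore the sum of three such progressions, starting at the $w_is$, minus three starting at $ds$, $b'$ and $s-b'$. Since the character is finite, the two triples can be matched in pairs that differ by integers. No starting point is a negative integer, so the weight zero cancels.

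The module $H^1$ is cyclic, with a generator of weight $d$. Its length is $(d-w_i)s$ for some $i$, namely the least order of a partial derivative of the equation of $S$ along the arc. So its weights are positive. Hence neither $H^0$ nor $H^1$ has the weight zero, and the fixed scheme of $U_0$ is smooth at $\xi$. The localization formula \cite{GP} now gives
\[
\frac{\mult([U_0])}{\mult(\Lambda_\lambda)}=\frac{\eu(H^1)}{\eu(H^0)}=\frac{(ds)!\,b'!\,(s-b')!}{(w_1s)!\,(w_2s)!\,(w_3s)!},
\]
where $\eu$ is the product of the weights. Multiply by $\binom s{b'}$.
\end{proof}

Solving \eqref{eq:dimension} for $b=1,2,\dots$ gives the table \eqref{eq:table}. For example, on the long arm of $E_8$ the first two right sides are $50$ and $8250$. So $\dim M_1=250$, and $\frac25\dim M_2-\frac3{25}250^2=8250$.

\subsection{Calculation of the characters}\label{calc}

\begin{theorem}\label{characters}
Let $G$ be simple and adjoint. If $\varpi_i$ is minuscule, then $M_i$ is the $i$th fundamental character. In the classical types the remaining $M_i$ are given by \eqref{eq:classical}. In the exceptional types, for each arm and each $b\le p$ in turn, $M_b$ is the only $W$-invariant Laurent polynomial of the form $z^{\varpi_b}+\text{lower terms}$ for which \eqref{eq:F} is an eigenfunction of $\cD_{b/p}$.
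\end{theorem}
\begin{proof}
We have already seen the minuscule case. Suppose two candidates for $M_b$ satisfy the equation, with the same $M_1,\dots,M_{b-1}$. Their difference is an eigenfunction. If it is nonzero, a maximal exponent $\mu<\varpi_b$ in it is dominant and has the same eigenvalue as $F_b$. Put $\beta=\varpi_b-\mu$. For $b=p$ this is impossible in every type, because
\[
E_1(\mu)-E_1(\varpi_p)=(\beta,\beta)+2(\beta,\rv-\varpi_p)>0.
\]
So let $b<p$. We must consider the equation
\beq\label{eq:resonance}
E_s(\mu)=E_s(b\varpi_1),\qquad s=b/p.
\eeq

\emph{Types $E_6,E_7,E_8$.} Here $b\le4$. Give the coroots square length $2$, write $\beta=\sum\beta_j\av_j$, and put $m=\beta_b$. Dominance of $\mu$ says that $(\beta,\av_j)\le\delta_{jb}$. So $2\le(\beta,\beta)\le m$.

The sequence $0,\beta_1,\dots,\beta_p$ is convex, except that its slope may drop by one at $b$. Its slope just before $b$ is positive, since $m>0$. It is therefore nondecreasing, and $\beta_j\ge m$ for $b\le j\le p$. The inequality at the central node shows that the coefficients at its other two neighbors add up to at least $m$. So $\beta$ has height at least $(p-b+2)m$, and
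\begin{align*}
E_s(\mu)-E_s(\varpi_b)&=(\beta,\beta)-2m+2s\operatorname{ht}\beta\\
&>2m(b-1)(p-b)/p\ \ge\ b(b-1)(1-s).
\end{align*}
The last expression is $E_s(b\varpi_1)-E_s(\varpi_b)$, by \eqref{eq:partition}. So \eqref{eq:resonance} has no solution.

\emph{Types $G_2,F_4$.} For $G_2$ the only candidate is $\mu=0$, and $E_{1/2}(\varpi_1)\neq0$. For $F_4$, normalize so that the highest weights of the representations of dimensions $26$ and $52$ have $((\mu,\mu),(\mu,\rv))=(1,\frac{11}2)$ and $(2,8)$. For $(b,p)=(1,3),(2,3),(1,2)$, the right side of \eqref{eq:resonance} is $-\frac83,-\frac{32}3,-6$. The possible left sides are $\{0\}$, $\{0,-\frac{19}3,-\frac{26}3\}$ and $\{0,-\frac92\}$, respectively. Again there is no solution.

\emph{Classical types.} Put $u=y+y^{-1}$. For $G^\vee=Sp_{2n},Spin_{2n+1},Spin_{2n}$, put respectively
\[
(k,c,q)=(2,0,1),\quad(1,2,u-2),\quad(0,0,u^2-4).
\]
The arm starting at the standard representation has $p=n-2+k$, and the nodes beyond $p$ are minuscule. In the standard coordinates, let $x_i=z_i+z_i^{-1}$. The characters $M'_b$ on the right side of \eqref{eq:classical} are the coefficients, for $b\le p$, of the series $f=y^pq^{-1}\prod_i(u+x_i)$.

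We first check that the $M'_b$ satisfy the equations, using a kernel identity of the kind studied in \cite{KNS}. With $\partial_i=\partial/\partial x_i$, we have
\[
\cD_s=\sum_i\Bigl((x_i^2-4)\partial_i^2+\bigl(x_i-s(kx_i+c)\bigr)\partial_i\Bigr)-2s\sum_{i\ne j}\frac{x_i^2-4}{x_i-x_j}\partial_i.
\]
Apply this to $\Psi=\prod_i(u+x_i)^s$, and substitute $x_i=(u+x_i)-u$. With $\vartheta=y\,\partial/\partial y$, the result is
\begin{align*}
(\cD_s+nps^2)\Psi&=\bigl((u^2-4)\partial_u^2+(u-s(2u-ku+c))\partial_u\bigr)\Psi\\
&=q^s\vartheta(q^{-s}\vartheta\Psi).
\end{align*}
Take $s=b/p$, multiply by $q^{-s}$, and extract the constant term in $y$. Since $q^{-s}\Psi=y^{-b}f^s$, we find that $F_b'=[y^b]f^s$ is an eigenfunction of $\cD_s$.

Suppose $b$ is the first index with $M_b\ne M'_b$. Then $b<p$. The top exponent of $M_b-M_b'$ is $(1^j)$ for some $j<b$. Let $\rho_1$ be the first coordinate of $\rv$, so $2\rho_1=2p+2-k$. Equation \eqref{eq:resonance} becomes
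\[
R=b-\frac jb,\qquad\text{where }R=\frac{2\rho_1(b-j)+j(j-1)}p.
\]
Since $2\rho_1>p$, we have $j>0$, and so $b\ge2$. Also $b$ divides $pj$, which excludes $b=p-1$.

Thus $b+1<p$, and we may use the next equation. With $s'=(b+1)/p$,
\[
F_{b+1}-F'_{b+1}=s'(M_{b+1}-M'_{b+1})+s'(s'-1)M_1(M_b-M_b').
\]
The exponents of the first term have all coordinates at most $1$. So $(2,1^{j-1})$ is a maximal exponent of this eigenfunction. Comparing eigenvalues gives $R=b+1-(j+3)/(b+1)$. The two expressions for $R$ force $j=b(2-b)\le0$, a contradiction.
\end{proof}

\section{Application to automorphic sheaves}

Let $\omega$ be the canonical bundle of $X$. For a Hecke modification $(E,E')$ at $x$, put $\pi_1(E,E')=E$ and $\pi_2(E,E')=E'$. Our convention is that $H_V\cF=\pi_{1*}(\pi_2^*\cF\otimes\mathrm{IC}_V)$, and that for a $T$-bundle $P$ the pair $(P,P(\delta x))$ has relative position $\delta$. Hecke functors preserve nilpotent singular support, and on nilpotent sheaves they are locally constant in $x$, by \cite{NY}.

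\subsection{Hecke operators on cycles}\label{hecke}
Let $G$ be adjoint. Choose an effective divisor $D_0$ away from $x$, and a section $\sigma$ of $L=\omega(D_0)$ that vanishes on the support of $D_0$ but not at $x$. This is possible in every genus, with $D_0\ne0$. Form the stack $\cM$ of Sect.~\ref{split}.

Take a $G(\cO_x)$-equivariant projective resolution of a Schubert variety of dimension $\ell$ in the affine Grassmannian. Let $\kappa(\delta)$ be the Euler characteristic of its fiber over $t^\delta$. The resolution defines a correspondence $\cH$, with smooth proper projections $\pi_1,\pi_2$ to $\Bun_G(X)$. Let $\cV$ be the relative cotangent bundle of $\pi_1$.

A tangent vector to a fiber of $\pi_1$ gives an element of $\frg_{E'}((t))/\frg_{E'}[[t]]$. Its residue pairing with a Higgs field $\varphi'$ on $E'$ defines a section of $\cV$ on $\cH\times_{\pi_2}\cM$. On the zero locus, $\varphi'$ pairs to zero with the vectors coming from $\frg_E[[t]]$, so it has no pole on $E$. The zero locus thus has a proper map $q$ to $\cM$, given by $(E,\varphi',a)$. Define an operator on cycle classes by
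\beq\label{eq:operator}
\hk(C)=q_*\bigl(\eu(\cV)_{\mathrm{loc}}\cap\pi_2^*C\bigr),
\eeq
where $\eu(\cV)_{\mathrm{loc}}$ is the top Chern class localized by the section \cite[14.1]{Fu}. The same formula defines $\hk$ on $\cM_0$, and $\hk$ commutes with $0^!$ by \cite[Chapter 6]{Fu}. We only use cycles of top dimension, which may be calculated in smooth charts.

\begin{prop}\label{shift}
We have $\hk[Z^\mu]=\sum_\delta\kappa(\delta)[Z^{\mu-\delta}]$.
\end{prop}
\begin{proof}
It suffices to compare the two sides over $\frt^\reg$. There we can trivialize $E'$ near $x$ so that $\varphi'=a\sigma$. The modifications $E$ on which $\varphi'$ has no pole are those given by cocharacters of $T$. The one of relative position $\delta$ defines an automorphism of $\cM$ over $\frt^\reg$ that lowers the type by $\delta$.

Put $Y=\pi_2^{-1}(E')$, and let $Y_\delta\subset Y$ be the locus where $E$ is this modification. We must calculate the degree of the part of $\eu(\cV)_{\mathrm{loc}}$ supported on $Y_\delta$. The torus $T$ acts on $Y$ and $\cV$, and preserves the section. The disjoint union of the $Y_\delta$ contains $Y^T$. By localization, the degree is the integral over $Y_\delta^T$ of $\eu(\cV)$ divided by the Euler class of the normal bundle.

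On $Y_\delta$, the relative tangent bundles of $\pi_1$ and $\pi_2$ differ in equivariant $K$-theory by the difference of the lattices $\frg_E[[t]]$ and $\frg_{E'}[[t]]$. This is $R-R^*$ for a representation $R$ of $T$ with nonzero weights. Its dimension is that of the orbit of $t^\delta$, so it is congruent to $\ell$ modulo $2$. The sign from $R$ therefore cancels the sign from dualizing, and $\eu(\cV)=\eu(TY)$ on $Y_\delta$. So the integral is $\chi(Y_\delta^T)=\chi(Y_\delta)=\kappa(\delta)$.
\end{proof}

\subsection{Characteristic cycles}\label{cc}
Now let $G$ be reductive, with center $Z_G$ and adjoint group $\bar G$. Fix a square root of $\omega$, and put $P_0=\rv(\omega^{-1})$.

As in Proposition~\ref{geometry}, the generically regular nilpotent Higgs bundles with their $B$-reductions form a smooth stack. It contracts onto the stack of pairs $(E_T,(\varphi_i))$ with all $\varphi_i\neq0$. For $\lambda$ dominant, let $\Lambda_\lambda\subset\Lambda$ be the component determined by $P_0(\lambda x)$ and its canonical sections. The pairs with given divisors form a torsor under $Z_G$-bundles. Moving all zeros to $x$ therefore shows that every generically regular component is a translate of some $\Lambda_\lambda$ by a $Z_G$-bundle.

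Let $\bar\lambda$ be the image of $\lambda$ for $\bar G$, and let $V_\lambda$ be the irreducible representation of highest weight $\lambda$. Define $M_\lambda$ to be the virtual representation of $G^\vee$ that has the central character of $V_\lambda$ and pulls back to $M_{\bar\lambda}$. These form a basis of the representation ring, unitriangular with respect to the $V_\lambda$.

\begin{prop}\label{euler}
The multiplicity of $\Lambda$ along $\Lambda_\lambda$ is $\dim M_\lambda$. If $V=\sum_\nu c_\nu M_\nu$, then every $\cF\in\Sh^c_\Lambda(\Bun_G(X))$ satisfies
\beq\label{eq:euler}
\chi(\Whit\,H_V\cF)=\sum\nolimits_\nu c_\nu\,\chi(\ms_\nu\cF).
\eeq
\end{prop}
\begin{proof}
First let $G$ be adjoint. We compare $\cM_0$ with $\Lambda$. Near $D_0$, a point of $\cM_0$ is a torsor under $\bigoplus_jL^{-m_j}$. Push it out along the inclusion into $\bigoplus_j\omega^{-m_j}$, and leave the Higgs bundle unchanged away from $D_0$. This maps $\cM_0$ onto the open substack of $\Lambda$ where $\varphi$ is regular at the zeros of $\sigma$. The map is a torsor under the sections of $\bigoplus_j\omega^{-m_j}/L^{-m_j}$, so it is smooth with connected fibers. It preserves types, and it changes nothing near $x$. The claim about multiplicities follows.

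Formula \eqref{eq:operator} also defines an operator $\hk$ on cycles in $\Lambda$, compatible with this smooth pullback. There the section of $\cV$ is the restriction of the covector $\pi_2^*\varphi'$ to the fibers of $\pi_1$. So the formulas for characteristic cycles under smooth pullback and proper pushforward \cite[9.4]{KS} say that
\[
CC(\pi_{1*}\pi_2^*\cF[\ell])=\hk\,CC(\cF).
\]

Let $c_\nu$ be the coefficient of $\Lambda_0$ in $\hk[\Lambda_\nu]$. Only finitely many are nonzero, by properness. Irregular components do not contribute to $\Lambda_0$. Apply $0^!$ to Proposition~\ref{shift}, and take the coefficient of $\Lambda_0$. Since $M_0=1$, we obtain $\sum_\nu c_\nu m_{\nu\mu}=\kappa(\mu)$. In other words,
\[
\sum\nolimits_\nu c_\nu M_\nu=\sum\nolimits_\mu\kappa(\mu)z^\mu.
\]

The Hecke kernel of $\pi_{1*}\pi_2^*[\ell]$ has stalk Euler characteristic $(-1)^\ell\kappa(\delta)$ at $t^\delta$. On the same connected component of the Grassmannian, the stalk Euler characteristic of $\mathrm{IC}_V$ is $(-1)^\ell$ times the multiplicity of the weight $\delta$ in $V$, by \cite{Lu}. So this kernel has the Grothendieck class of the virtual representation $\sum\kappa(\mu)z^\mu$. Since $\Whit\simeq\ms_0$ by \cite{NT}, we have proved \eqref{eq:euler} for this class. As the Schubert variety varies these classes span the representation ring, by triangularity.

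For general $G$, the nilpotent cone and the correspondence $\cH$ are pulled back along the smooth map $\Bun_G(X)\to\Bun_{\bar G}(X)$. This gives the multiplicities. It also shows that the coefficient $c_{\bar\nu}$ is the sum of the coefficients of $\Lambda_0$ in $\hk[K]$, over the components $K$ lying over $\Lambda_{\bar\nu}$.

If $K$ contributes, then it contains a modification at $x$ of the Kostant point. Take a trait through this point with general generic point in $K$. The pair $(E_T,(\varphi_i))$ extends over the trait, and its special value agrees with the Kostant pair away from $x$. So this value is $P_0(\nu x)$ with its canonical sections, and $K=\Lambda_\nu$. The coweight $\nu$ is determined by $\bar\nu$ and the connected component of the Schubert variety. So only one $K$ can contribute, and \eqref{eq:euler} follows from the adjoint case.
\end{proof}

\subsection{Microstalks along the generically regular components}\label{micro}
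We use the following results, transported by the Riemann--Hilbert correspondence. Let $\coeff$ be the first Whittaker coefficient of $D$-modules, with the shift of \cite{FR}.

\begin{itemize}
\item Hecke functors are $t$-exact on the quotient of the category of nilpotent sheaves by those whose singular support has no generically regular point \cite[Theorems C and E]{FR}. In particular $\Whit\circ H_V$ is $t$-exact.
\item On ind-constructible nilpotent sheaves, $\coeff$ factors through this quotient and is $t$-exact. On constructible ones, its Euler characteristic is the multiplicity of $\Lambda_0$ in the characteristic cycle \cite[Theorem D]{FR}.
\item The geometric Langlands equivalence \cite{GLC} takes Hecke functors to tensor products with tautological bundles, and takes $\coeff$ to global sections, up to shift. Objects supported at the trivial local system correspond to ind-constructible nilpotent sheaves.
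\end{itemize}

\begin{prop}\label{positive}
For each dominant $\nu$ there is a perverse $\cF_\nu\in\Sh^c_\Lambda(\Bun_G(X))$ with
\[
\chi(\Whit\,H_V\cF_\nu)=\dim\Hom(V_\nu,V)\quad\text{for all }V.
\]
Consequently $M_\lambda$ is an actual representation.
\end{prop}
\begin{proof}
Push an irreducible representation forward along the inclusion $BG^\vee\to\Loc_{G^\vee}(X)$ of the trivial local system. For a suitable choice of representation and shift, the corresponding nilpotent sheaf $\cF$ satisfies $\coeff(H_V\cF)\simeq\Hom(V_\nu,V)$. By exactness we may replace $\cF$ by its zeroth perverse cohomology.

This is a filtered union of constructible perverse subsheaves, all with nilpotent singular support. Choose one of them, $\cF_\nu$, on which the exact functor $\coeff\circ H_{V_\nu}$ is nonzero. For every other irreducible $V$, the functor $\coeff\circ H_V$ vanishes on it. This proves the first claim. By \eqref{eq:euler}, the multiplicity of $V_\nu$ in $M_\lambda$ is $\chi(\ms_\lambda\cF_\nu)$, which is nonnegative because microstalks are exact.
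\end{proof}

Both $\ms_\lambda$ and $\Whit\circ H_{M_\lambda}$ are now $t$-exact. They depend only on the restriction of a sheaf to a quasicompact open substack, and by Proposition~\ref{euler} they have the same Euler characteristic. Proposition~\ref{functors} gives our main result.

\begin{theorem}\label{main}
Let $G$ be a connected reductive group, $X$ a curve of any genus, and $\lambda$ a dominant coweight. There is an isomorphism of functors
\[
\ms_\lambda\simeq\Whit\circ H_{M_\lambda}\simeq\bigoplus_{\nu\le\lambda}\bigl(\Whit\circ H_{V_\nu}\bigr)^{\oplus[M_\lambda:V_\nu]}
\]
on $\Sh^c_\Lambda(\Bun_G(X))$, and $[M_\lambda:V_\lambda]=1$. The global nilpotent cone has multiplicity $\dim M_\lambda$ along $\Lambda_\lambda$. The representation $M_\lambda$ is independent of $X$, and is given by \eqref{eq:prod} and Theorem~\ref{characters}.
\end{theorem}

Finally, let $D=\sum\lambda_jx_j$ be a divisor with dominant coefficients at distinct points, and put $\lambda=\sum\lambda_j$. By the Casselman--Shalika formula \cite{FGV} and local constancy of Hecke functors, the Whittaker coefficient of $D$ on nilpotent sheaves is, up to shift and the choice of duality convention,
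\[
\Whit_D=\Whit\circ H_{\bigotimes_jV_{\lambda_j}}.
\]

\begin{cor}\label{summand}
On $\Sh^c_\Lambda(\Bun_G(X))$, the functor $\Whit_D$ is a direct summand of the microstalk $\ms_\lambda$. It is isomorphic to $\ms_\lambda$ if and only if every $\lambda_j$ pairs to $0$ or $1$ with every positive root.
\end{cor}
\begin{proof}
We have $M_\lambda=\bigotimes_jM_{\lambda_j}$, which contains $\bigotimes_jV_{\lambda_j}$. Evaluating on the sheaves $\cF_\nu$ shows that the two functors are isomorphic only if every $M_{\lambda_j}$ is irreducible. A tensor product of two nontrivial representations of a simple group is reducible. By \eqref{eq:classical}, and by comparing \eqref{eq:table} with the dimensions of the fundamental representations, $M_i$ is irreducible exactly when $\varpi_i$ is minuscule.
\end{proof}

\begin{thebibliography}{BBMY}

\bibitem[AB]{AB} D.~Abramovich and A.~Bertram, \emph{The formula $12=10+2\times1$ and its generalizations: counting rational curves on $\mathbf F_2$}, Contemp. Math. 276 (2001).

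\bibitem[BF]{BF} D.~Z.~Bai and D.~Fang, \emph{Non-reduced components of global nilpotent cones}, arXiv:2604.01331.

\bibitem[BBMY]{BBMY} R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen and Z.~Yun, \emph{Affine Springer fiber and the small quantum group}, arXiv:2604.11966.

\bibitem[Bo]{Bo} E.~Bogdanova, \emph{Non-vanishing of quantum geometric Whittaker coefficients}, arXiv:2508.19058.

\bibitem[BMO]{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem[BG]{BG} J.~Bryan and A.~Gholampour, \emph{Root systems and the quantum cohomology of ADE resolutions}, Algebra Number Theory 2 (2008).

\bibitem[dFD]{dFD} T.~de Fernex and R.~Docampo, \emph{Terminal valuations and the Nash problem}, Invent. Math. 203 (2016).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

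\bibitem[EG]{EG} D.~Edidin and W.~Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998).

\bibitem[FR]{FR} J.~F\ae rgeman and S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GLC]{GLC} D.~Gaitsgory, S.~Raskin, et al., \emph{Proof of the geometric Langlands conjecture I--V}, 2024. Part I, arXiv:2405.03599, states the normalization and the restricted version used here.

\bibitem[Go]{Go} M.~Gonz\'alez, \emph{Very stable regular $G$-Higgs bundles}, arXiv:2503.01289.

\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

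\bibitem[HH]{HH} T.~Hausel and N.~Hitchin, \emph{Very stable Higgs bundles, equivariant multiplicity and mirror symmetry}, Invent. Math. 228 (2022).

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[KNS]{KNS} Y.~Komori, M.~Noumi and J.~Shiraishi, \emph{Kernel functions for difference operators of Ruijsenaars type and their applications}, SIGMA 5 (2009).

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque 101--102 (1983).

\bibitem[NT]{NT} D.~Nadler and J.~Taylor, \emph{The Whittaker functional is a shifted microstalk}, arXiv:2206.09216.

\bibitem[NY]{NY} D.~Nadler and Z.~Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

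\bibitem[Sl]{Sl} P.~Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.

\bibitem[St]{St} R.~Stanley, \emph{Some combinatorial properties of Jack symmetric functions}, Adv. Math. 77 (1989).

\bibitem[Y]{Y} Z.~Yun, \emph{Global Springer theory}, Adv. Math. 228 (2011).

\end{thebibliography}

\end{document}
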